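\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\eps}{\epsilon}

\title{Theta series of four-manifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson's theorem determines the theta series of a definite smooth four-manifold. By work of Kudla and Millson, a bundle of indefinite four-manifolds over a base of dimension $b_+$ also has a theta series, whose coefficients are Noether-Lefschetz numbers. We prove that for a smooth bundle with simply connected fiber and arbitrary monodromy, this series is divisible by $\vartheta^{b_--b_+}$. For the fibers $p\CP\#q\CPb$ with $p$ even and $2q\geq 3p$, there is no other rational constraint. This determines all linear relations among the Kudla-Millson classes of smooth bundles with these fibers. As an application, we compute the image of the smooth mapping class group of $2\CP\#q\CPb$ in the second rational homology of the topological one.
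\end{abstract}

\maketitle

\section{Introduction}\noindent
The intersection form of a closed, oriented, simply connected four-manifold $X$ is a unimodular lattice $L=H^2(X,\Z)$, of signature $(p,q)=(b_+,b_-)$. A bundle with oriented fiber $X$ over a base $B$ gives a local system $\cL$ of such lattices. Choose a maximal positive subbundle $H^+\subset\cL\otimes\R$. It is $p$ real conditions on $b\in B$ for a class $v\in\cL_b$ to be orthogonal to $H^+_b$, so these pairs $(b,v)$ can be counted when $\dim B=p$.

\begin{defn}
A family is a bundle with oriented fiber $X$ over a closed oriented smooth manifold $B$ of dimension $p$, together with an orientation of $H^+$. It is called smooth or topological according to its structure group. The base need not be connected.
\end{defn}\noindent
Let $N_n$ be the signed number of pairs $(b,v)$ with $v^2=-n$ and $v\perp H^+_b$; see Section \ref{nl} for the precise definition. In particular, $N_0$ is the Euler number $e$ of $H^+$. These integers are real analogues of the Noether-Lefschetz numbers of a family of K3 surfaces \cite{mp}. They form the theta series of the family,
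\begin{equation}\label{theta}
\Theta(\tau)=\sum_{n\geq 0}N_n\,x^n,\qquad x=e^{\pi i\tau}.
\end{equation}
When $p$ is odd, the symmetry $v\mapsto -v$ forces $\Theta=0$, so {\it we assume throughout that $p$ is even}. Kudla and Millson \cite{km} proved that $\Theta$ is a modular form of weight $(p+q)/2$.

Let $\Gamma\subset O(L)$ be the subgroup preserving the orientation of maximal positive subspaces, and let $\Diff_+(X)$ and $\Homeo_+(X)$ be its preimages in the groups of orientation preserving diffeomorphisms and homeomorphisms. Then $N_n$ is the value on $[B]$ of a class $z_n\in H^p(\Gamma,\Q)$, which we call a Kudla-Millson class.

\begin{question}\label{problem}
Which modular forms are theta series of smooth families? Rationally, this asks for the linear relations among the classes $z_n$ in $H^p(B\Diff_+(X),\Q)$.
\end{question}\noindent
For $p=0$ and $B$ a point, $\Theta$ is the usual theta series of a definite lattice. The answer is then Donaldson's theorem \cite{don}, which is equivalent to the formula
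$$\Theta=\vartheta^q,\qquad \vartheta=\sum_{n\in\Z}x^{n^2}.$$
For indefinite forms, special cycles were introduced as characteristic classes of manifold bundles by Tshishiku \cite{tsh}. With an appendix by Krannich, he showed that such classes survive to finite covers of $B\Diff$ for connected sums of $S^{2k}\times S^{2k}$ with $k$ large. The proof uses surgery theory, and their survival in dimension four was left open there.

To state our answer, put
$$F=\Big(\sum_{n\in\Z}(-x)^{n^2}\Big)^4-\Big(\sum_{n\in\Z}x^{(n+1/2)^2}\Big)^4=1-24x+24x^2-\cdots.$$
Let $\Mod_k$ be the weight $k$ part of the polynomial ring $\Q[F,\vartheta^8]$, whose generators have weights 2 and 4. It contains the Eisenstein series $E_4=(F^2+3\vartheta^8)/4$ when $k=4$. Write $X_{p,q}=p\CP\#q\CPb$.

\begin{thm}\label{main}
Let $X$ be a closed, oriented, simply connected smooth four-manifold with $b_+=p$ even and $b_-=q$.
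\begin{itemize}
\item[(a)] The theta series of every smooth family with fiber $X$ satisfies
$$\Theta\in\vartheta^{q-p}\cdot\Mod_p.$$
\item[(b)] If $X=X_{p,q}$ and $2q\geq 3p$, then every element of $\vartheta^{q-p}\cdot\Mod_p$, multiplied by some positive integer, is the theta series of a smooth family.
\item[(c)] If $X=X_{p,q}$, $p>0$, and $0<8j<q-3p/2$, then a nonzero multiple of $E_4^j\,\vartheta^{q-p-8j}F^{p/2}$ is the theta series of a topological family. These series are linearly independent modulo $\vartheta^{q-p}\cdot\Mod_p$.
\end{itemize}
\end{thm}\noindent
Thus the classes $z_n$ span a space of dimension at most $\lfloor p/4\rfloor+1$ on $B\Diff_+(X)$, for every $q$ and every smooth structure. In case (b), the classes $z_0,\dots,z_{\lfloor p/4\rfloor}$ form a basis of this space. On $B\Homeo_+(X_{p,q})$, the dimension of the span grows linearly with $q$.

For $p=2$, part (a) expresses every Noether-Lefschetz number of a smooth family through the Euler number:
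$$\Theta=e\cdot\vartheta^{q-2}F=e\cdot\big(1+2(q-14)x+\cdots\big).$$
In this case the Kudla-Millson classes detect all of $H_2(\Gamma,\Q)$, and we obtain a statement about mapping class groups.

\begin{thm}\label{mcg}
Let $X=X_{2,q}$ with $q\geq 5$. The target of the natural map
$$H_2(\pi_0\Diff_+(X),\Q)\to H_2(\pi_0\Homeo_+(X),\Q)$$
has dimension $\lfloor (q+5)/8\rfloor$, and its image has dimension one.
\end{thm}

\section{Outline of the method}\label{outline}\noindent
The model for Theorem \ref{main}(a) is the Seiberg-Witten proof of Donaldson's theorem; see \cite{nic}. That proof has two halves. Gauge theory shows that a definite intersection form has no short characteristic vectors. Elkies \cite{elkies} observed that characteristic vectors give the expansion of the theta series at a second cusp, so that their absence determines the series.

We carry out both halves for the Kudla-Millson series. An indefinite lattice has many characteristic vectors $c$ with $c^2>p-q$. In Section \ref{gauge} we show that their Noether-Lefschetz numbers vanish in a smooth family. The argument of Elkies, given in Section \ref{reduction}, then applies.

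The closest earlier result is due to Baraglia \cite{bar1}, who proved that the Euler class of $H^+$ vanishes if the monodromy {\it preserves} a characteristic vector with $c^2>p-q$. Constraints of this kind produce non-smoothable topological bundles \cite{bar1,kkn}. They also show that the smooth mapping class group of $X_{2,q}$ does not split over $O(L)$ for $q\geq 11$ \cite{bar2}. For a general family no spin$^c$ structure has finite orbit, so we work on an infinite cover of the base. Sums over orbits of spin$^c$ structures were used by Ruberman \cite{rub}, and later in \cite{bar2,kl}. The local analysis is that of the wall crossing formula of Li and Liu \cite{ll}; see also \cite{bk}. For a single manifold with $b_+=1$, the relation between wall crossing and indefinite theta functions goes back to \cite{gz,mw}.

For Theorem \ref{main}(b) we need smooth families with $\Theta\neq 0$. In Section \ref{construct} we map a right-angled polygon group to the smooth mapping class group, using reflections in embedded spheres. The relations are supplied by Gabai's light bulb theorem \cite{gabai}; compare \cite{liu} for another use of light bulb techniques to lift isometries. This gives a family with fiber $X_{2,3}$ and theta series proportional to $\vartheta F$, and one with fiber $X_{4,6}$ and theta series proportional to $\vartheta^{10}$. Their connected sums and blow ups account for everything allowed by part (a).

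\section{Noether-Lefschetz Numbers}\label{nl}\noindent
In this section and the next, only the local system matters. Let $B$ be a closed oriented $p$-manifold, and let $\cL$ be a local system of lattices on $B$ with a nondegenerate $\Q$-valued form of signature $(p,q)$. Choose an orthogonal splitting
$$\cL\otimes\R=H^+\oplus H^-,\qquad v=v^++v^-,\qquad v^2=|v^+|^2-|v^-|^2,$$
into smooth positive and negative subbundles, and suppose that $H^+$ is oriented.

We regard $\cL$ as a covering space of $B$. The pullback of $H^+$ to this space has a tautological section
$$s(b,v)=v^+.$$
Let $Z\subset\cL$ be a union of components on which $v^2$ is constant. A bound for $|v^+|$ on $Z$ also bounds $|v^-|$, so the function $|s|$ is proper on $Z$.

\begin{defn}
The Noether-Lefschetz number $N(Z)\in\Z$ is the signed number of zeros of a generic compactly supported perturbation of $s|_Z$. We write $N_n$ for $N(\{v^2=-n\})$.
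\end{defn}\noindent
This relative Euler number does not depend on $H^+$, because the space of splittings is connected. It is additive in $Z$, and it is invariant under bordism of $(B,\cL)$ with oriented $H^+$. If $v\neq 0$ and $v^2\geq 0$, then $v^+\neq 0$. Hence $N_n=0$ for $n<0$, and only the zero vector contributes to $N_0=e$.

For an external direct sum over $B_1\times B_2$ we have
\begin{equation}\label{product}
N(Z_1\times Z_2)=N(Z_1)\,N(Z_2).
\end{equation}
This includes the case where $B_2$ is a point and $\cL_2$ is negative definite. Then $N(Z_2)$ is the cardinality of $Z_2$.

Now suppose that $\cL$ is integral and unimodular, and define $\Theta$ by (\ref{theta}). By (\ref{product}), it is multiplicative in direct sums. A vector $c$ is characteristic if $c\cdot v\equiv v^2 \pmod 2$ for all $v$. This implies $c^2\equiv p-q\pmod 8$. We define the {\it shadow} of $\Theta$ by
$$\Theta^{\sh}(\tau)=\sum_{m\geq 0}N^{\sh}_m\,x^{m/4},\qquad N_m^{\sh}=N(\{c\text{ characteristic},\ c^2=-m\}).$$

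\begin{thm}\label{kmthm}\cite{km}
The series $\Theta$ and $\Theta^{\sh}$ converge on the upper half-plane. With $J(\tau)=\tau^p(\tau/i)^{(q-p)/2}$, they satisfy
$$\Theta(-1/\tau)=J(\tau)\,\Theta(\tau),\qquad \Theta(1-1/\tau)=J(\tau)\,\Theta^{\sh}(\tau).$$
\end{thm}
\begin{proof}
We recall the argument, since we need odd lattices and the sign of the constant term. Let $U$ be the Mathai-Quillen Thom form of $H^+$, for the connection obtained by projecting the flat one, scaled to have Gaussian factor $e^{-2\pi|v^+|^2}$. For a local flat section $v$ of $\cL\otimes\R$ and $y=\operatorname{Im}\tau$, define a $p$-form on $B$ by
$$\varphi(v,\tau)=e^{-\pi i\tau v^2}\,(\sqrt y\,v^+)^*U.$$
Up to a constant, this is the pullback of the Kudla-Millson form \cite{bran,garcia}. Explicitly, in orthonormal coordinates $t_1,\dots,t_q$ on $H^-_b$, its coefficients are linear combinations, independent of $\tau$, of the functions
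$$y^{p/2}e^{-\pi i\bar\tau|v^+|^2}\prod_{j=1}^q g_{n_j}(t_j,\tau),\qquad n_1+\dots+n_q=p,$$
where $g_n(t,\tau)=\big(e^{-\partial_t^2/8\pi y}\,t^n\big)e^{\pi i\tau t^2}$.

The Fourier transform of $g_n(\cdot,-1/\tau)$ is $\tau^n(\tau/i)^{1/2}g_n(\cdot,\tau)$; see \textsection 3 of \cite{borch}. Each positive coordinate contributes a factor $(\tau/i)^{-1/2}$. So $\varphi(\cdot,-1/\tau)$ has Fourier transform $J(\tau)\varphi(\cdot,\tau)$. For $v\in\cL_b$ we also have $\varphi(v,\tau+1)=(-1)^{c\cdot v}\varphi(v,\tau)$, with $c$ any characteristic vector. Poisson summation on the unimodular lattice $\cL_b$ now gives
\begin{align*}
\sum_v\varphi(v,-1/\tau)&=J(\tau)\sum_v\varphi(v,\tau),\\
\sum_v\varphi(v,1-1/\tau)&=J(\tau)\sum_{c\text{ characteristic}}\varphi(c/2,\tau).
\end{align*}
These sums converge absolutely and uniformly on $B$.

The form $U$ differs from a compactly supported Thom form by the differential of a rapidly decreasing form. Therefore $\int_Z(\lambda s)^*U=N(Z)$ for every $\lambda>0$. Integrating the two identities over $B$ proves the theorem.
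\end{proof}

\section{Reduction to the Shadow}\label{reduction}\noindent
The theta group is generated by $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$. It has two cusps, $\infty$ and $1$. It is conjugate to $\Gamma_0(2)$, so its ring of modular forms is free on generators of weights 2 and 4. The forms $F$ and $\vartheta^8$ have these weights, and $\vartheta^8$ is not a multiple of $F^2$. Hence $\Mod_k$ is the space of weight $k$ forms for the theta group with rational Fourier coefficients. The next lemma is the argument of \cite{elkies}.

\begin{lemma}\label{shadow}
Let $\cL$ be unimodular, and let $a\equiv q-p\pmod 8$. If $N^{\sh}_m=0$ for all $m<a$, then
$$\Theta\in\vartheta^a\cdot\Mod_k,\qquad k=(p+q-a)/2.$$
\end{lemma}
\begin{proof}
The function $\vartheta$ has no zeros in the upper half-plane, so $f=\Theta/\vartheta^a$ is holomorphic. It is a power series in $x$ with rational coefficients. We have
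$$\vartheta(-1/\tau)=(\tau/i)^{1/2}\vartheta(\tau),\qquad \vartheta(1-1/\tau)=(\tau/i)^{1/2}\vartheta_2(\tau),$$
where $\vartheta_2=\sum x^{(n+1/2)^2}=2x^{1/4}+\cdots$. Since $(q-p-a)/2$ is a multiple of 4, Theorem \ref{kmthm} gives
$$f(-1/\tau)=\tau^kf(\tau),\qquad \tau^{-k}f(1-1/\tau)=\Theta^{\sh}(\tau)/\vartheta_2(\tau)^a.$$
By hypothesis, the last quotient is bounded as $\operatorname{Im}\tau\to\infty$. So $f$ is holomorphic at both cusps.
\end{proof}

\begin{cor}\label{odd}
Let $\cL$ be odd unimodular, and write $q-p=a+8r$ with $1\leq a\leq 8$. Then $\Theta\in\vartheta^a\cdot\Mod_{p+4r}$.
\end{cor}
\begin{proof}
The zero vector is not characteristic, so $N_0^{\sh}=0$. The remaining $N_m^{\sh}$ with $m<a$ vanish because $c^2\equiv -a\pmod 8$.
\end{proof}

\section{Gauge Theory}\label{gauge}\noindent
This section contains the only obstruction that comes from smoothness. We use the standard compactness, transversality, and orientation theory for the Seiberg-Witten equations, for which see \cite{nic}, and \cite{ll} for families.

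\begin{thm}\label{vanish}
Consider a smooth family with simply connected fiber $X$. Let $Z\subset\cL$ be a union of components consisting of characteristic vectors with $c^2=p-q+8d$, where $d\geq 1$. Then $N(Z)=0$.
\end{thm}
\begin{proof}
Choose a metric on the fibers, and take $H^+$ to be the bundle of self-dual harmonic forms. A point $z=(b,c)\in Z$ determines a Riemannian four-manifold $X_b$ and an isomorphism class of spin$^c$ structures on it. The Dirac operator has complex index $d$.

The spin$^c$ structures can be chosen smoothly on small open sets of $Z$, and two choices are identified uniquely up to gauge transformations. So the gauge equivalence classes of pairs $(A,\Phi)$ form a space $\mathcal B\to Z$, with an open subset $\mathcal B^*$ where $\Phi\neq 0$. Given a smooth family $\eta=(\eta_z)$ of self-dual forms, we consider the equations
\begin{equation}\label{sw}
D_A\Phi=0,\qquad F_A^+=\sigma(\Phi)+i\eta_z,
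\end{equation}
where $\sigma$ is the usual quadratic map.

\medskip\noindent
{\bf Step 1: compactness.} Assume that $\sup|\eta|<1$. The metrics come from the compact base $B$, so the Weitzenb\"ock estimate bounds $\sup|\Phi|$ independently of $z$. It follows that $F_A^+$ is bounded, and so is its harmonic part. Hence there is a constant $C$, independent of $\eta$, such that $|s(z)|\leq C$ whenever (\ref{sw}) has a solution over $z$.

Fix a regular value $R>C$ of the proper function $|s|$. Then $Z_R=\{|s|\leq R\}$ is a compact oriented $p$-manifold with boundary, and from now on we work over $Z_R$. The space $\mathfrak M\subset\mathcal B$ of solutions is compact, and it has no points over $\partial Z_R$.

\medskip\noindent
{\bf Step 2: reducibles.} A solution with $\Phi=0$ exists over $z$ exactly when $z$ is a zero of a section $s_\eta$ of $H^+$. This section is the sum of $s$ and a fixed multiple of the harmonic part of $\eta$. The solution is then unique up to gauge, since $b_1(X)=0$. By Step 1, the sections $s_{t\eta}$ with $0\leq t\leq 1$ do not vanish on $\partial Z_R$.

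Choose $\eta$ so that $s_\eta$ has transverse zeros $z_1,\dots,z_l$, with signs $\eps_1,\dots,\eps_l$. Then
$$N(Z)=\eps_1+\dots+\eps_l.$$
Near $z_i$, add to $\eta$ a small term $\kappa(z)\,d^+a$, where $\kappa$ is a bump function equal to 1 at $z_i$ and $a$ is a one-form on $X$. This leaves $s_\eta$ unchanged and translates the reducible connection $A_i$ by $ia$. Because $d>0$, a generic choice of $a$ makes $D_{A_i}$ surjective.

These conditions on $\eta$ are open. After a further generic perturbation, $\mathfrak M^*=\mathfrak M\cap\mathcal B^*$ is cut out transversely. It is a manifold of dimension
$$(2d-1-p)+p=2d-1.$$

\medskip\noindent
{\bf Step 3: links.} The linearized equations, with gauge fixing, are homotopic to the sum of $d^*+d^+$, the complex linear operator $D_A$, and the zero map on $T_zZ$. So the orientations of $Z$ and $H^+$ orient $\mathfrak M^*$.

At the reducible over $z_i$, the linearization on the Coulomb slice is surjective, because $D_{A_i}$ is surjective and $ds_\eta:T_{z_i}Z\to H^+$ is an isomorphism. Its kernel is $\ker D_{A_i}\simeq\C^d$. By the implicit function theorem, the nearby solutions in the slice form an $S^1$-equivariant graph over a ball in $\C^d$. Therefore a neighborhood of the reducible in $\mathfrak M$ is a cone on $\mathbb P_i=\mathbb P(\ker D_{A_i})$.

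In this chart, the factors $\det T_{z_i}Z$ and $\det H^+$ of the orientation are identified by $ds_\eta$. Hence the link carries $\eps_i$ times its complex orientation, up to a sign independent of $i$. Removing the cones from $\mathfrak M$ leaves a compact oriented manifold with boundary, and we get
\begin{equation}\label{null}
\sum_i\eps_i\,[\mathbb P_i]=0\quad\text{in }H_{2d-2}(\mathcal B^*,\Z).
\end{equation}

\medskip\noindent
{\bf Step 4: evaluation.} Let $\pi:\mathcal X\to\mathcal B^*$ be the pullback of our bundle. The gauge group acts freely on irreducible pairs, so the determinant lines of the spin$^c$ structures descend to a line bundle $\mathbb L$ on $\mathcal X$. Using the Euler class of the vertical tangent bundle, set
$$\mu=\pi_*\big(c_1(\mathbb L)\cup e(T_\pi)\big)\in H^2(\mathcal B^*,\Z).$$
The constant gauge transformations act with weight 1 on spinors and with weight 2 on the determinant line. Thus $c_1(\mathbb L)$ restricts to $c+2h$ on $X\times\mathbb P_i$, where $h$ is the hyperplane class. It follows that $\mu|_{\mathbb P_i}=2\chi(X)h$. Evaluating $\mu^{d-1}$ on (\ref{null}) gives
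$$(2\chi(X))^{d-1}N(Z)=0.$$
Since $\chi(X)=2+p+q>0$, the theorem follows.
\end{proof}

\section{Constructing Smooth Families}\label{construct}\noindent
In this section we work with homology classes, and $\Diff_\partial$ denotes the diffeomorphisms which are the identity near the boundary. For $m=1,2$ we define a negative definite four-manifold $C_m$ containing a sphere $\Sigma$ of square $-2m$:
\begin{itemize}
\item $C_1$ is the disk bundle over $S^2$ of Euler number $-2$, and $\Sigma$ is its zero section;
\item $C_2$ is the complement of an open ball in $\CPb$, and $\Sigma$ is a conic.
\end{itemize}
Taking connected sums in the interior, put
$$Y_m=C_m\#(S^2\times S^2),\qquad P_m=Y_m\#\CP\#\CPb.$$
These manifolds are simply connected, of signature $(1,2)$ and $(2,3)$ respectively. We have $P_m\simeq C_m\#X_{2,2}$. In particular, $P_2$ is the complement of a ball in $X_{2,3}$.

\begin{prop}\label{euler}
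For $m=1,2$, there is a bundle with structure group $\Diff_\partial(P_m)$ over a closed oriented surface $B_m$, such that $H^+$ is oriented and has nonzero Euler number.
\end{prop}\noindent
The proof relies on the following case of the light bulb theorem.

\begin{thm}\label{bulb}\cite{gabai}
In a simply connected smooth four-manifold, let $G$ be an embedded sphere with trivial normal bundle. Two homotopic embedded spheres, each meeting $G$ transversely in one point, are ambiently isotopic.
\end{thm}\noindent
We also use two kinds of reflections. An embedded sphere of class $u$ and square $2$ has a Dehn twist, supported near the sphere, which acts by $R_u(z)=z-(z\cdot u)u$.

An oriented sphere of class $v$ and square $1$ has a tubular neighborhood $\CP\setminus D^4$, and this identification is unique up to isotopy. The oriented frame bundle of $\CP$ is connected and simply connected, so
$$\pi_0\Diff_\partial(\CP\setminus D^4)\simeq\pi_0\Diff(\CP).$$
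Complex conjugation therefore defines a mapping class of order two, supported near the sphere, which acts by $z\mapsto z-2(z\cdot v)v$. It depends only on the isotopy class of the oriented sphere.

\begin{proof}[Proof of Proposition \ref{euler}]
Let $K=H_2(Y_m,\Z)$, and let $\alpha,\beta$ be the classes of the two factors of $S^2\times S^2$.

\medskip\noindent
{\bf Step 1: a closed polygon.} The classes
$$u=\alpha+\beta,\qquad u'=(m+1)\alpha+\beta+\Sigma,\qquad u''=\alpha+(m+1)\beta-\Sigma$$
all have square 2. Each is represented by an embedded sphere in $Y_m$: take the graph of a self-map of $S^2$, and in the last two cases tube it to $\pm\Sigma$. Since $u\cdot u'=u\cdot u''>0$, the three classes lie on the same sheet of the hyperboloid $\{w^2=2\}\subset K\otimes\R$. They satisfy $u'+u''=(m+2)u$. So with $k=m+4$, the sequence
$$(u_1,\dots,u_k)=(u,\dots,u,-u',-u'')$$
has sum zero. It has $m+2$ terms on one sheet and $2$ terms on the other. Let $U_i\subset Y_m$ be a sphere representing $u_i$.

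View $\CP\#\CPb$ as a sphere bundle over $S^2$. Let $G$ be a fiber, of class $g$. Let $S$ and $S'$ be disjoint sections, of classes $\ell$ and $\ell-g$, where $\ell^2=\ell\cdot g=1$. For $w\in K\otimes\R$, the Eichler transformation $T_w$ is the isometry
$$T_w(g)=g,\qquad T_w(\ell)=\ell+w-\tfrac12w^2g,\qquad T_w(z)=z-(z\cdot w)g\quad(z\in K).$$
We have $T_wT_{w'}=T_{w+w'}$. Put $w_i=u_1+\dots+u_i$ and $v_i=T_{w_i}(\ell)$, with indices modulo $k$. Then
\begin{equation}\label{pair}
(v_{i-1},v_i)=T_{w_{i-1}}(\ell,\ \ell-g+u_i).
\end{equation}
In particular $v_i^2=1$, $v_{i-1}\cdot v_i=0$, and $v_i\cdot g=1$.

\medskip\noindent
{\bf Step 2: the monodromy.} A direct calculation gives $T_{u_i}=R_{u_i-g}R_{u_i}$. The class $u_i-g$ is represented by $U_i$ tubed to a reversed parallel copy of $G$. This sphere and $U_i$ are both disjoint from $G$. Hence each $T_{w_i}$ is induced by some $\phi_i\in\Diff_\partial(P_m)$ which is the identity near $G$.

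Tube $S'$ to $U_i$ along an arc avoiding $S$ and $G$. By (\ref{pair}), the spheres
$$\phi_{i-1}(S)\qquad\text{and}\qquad\phi_{i-1}(S'\#U_i)$$
represent $v_{i-1}$ and $v_i$. They are disjoint, and each meets $G$ transversely in one point.

As $i$ varies, every class $v_i$ receives two representatives in this way. They are homotopic because $P_m$ is simply connected, so they are isotopic by Theorem \ref{bulb}. They therefore define the same reflection $\rho_i\in\pi_0\Diff_\partial(P_m)$. Reflections in disjoint spheres commute, and so
$$\rho_i^2=1,\qquad \rho_{i-1}\rho_i=\rho_i\rho_{i-1}\qquad(i\in\Z/k).$$

These relations present the reflection group $W$ of a right-angled $k$-gon $\Pi$ in the hyperbolic plane $\mathbb H$. The commutator subgroup $W'$ has index $2^k$, acts freely, and preserves orientation. Let $B_m=W'\backslash\mathbb H$. Since $B_m$ is two-dimensional, the homomorphism $W'\to\pi_0\Diff_\partial(P_m)$ is the monodromy of a smooth bundle. Each $\rho_i$ reverses the orientation of positive planes, so $W'$ preserves it.

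\medskip\noindent
{\bf Step 3: the Euler number.} Let $\mathcal D$ be the contractible space of positive planes in $H_2(P_m,\R)$, and orient its tautological bundle. Define a piecewise smooth map $\Pi\to\mathcal D$ as follows. Send the vertex between sides $i-1$ and $i$ to the plane $V_i=\langle v_{i-1},v_i\rangle$. Send side $i$ into the connected set of planes containing $v_i$. Then extend over the interior.

The reflection $\rho_i$ fixes every plane containing $v_i$. So the map extends $W$-equivariantly to $\mathbb H$, and it defines $H^+$ on $B_m$. Let $\Omega$ be the curvature form of the connection on the tautological bundle given by orthogonal projection. Each $\rho_i$ reverses both $\Omega$ and the orientation of $\mathbb H$. Thus the $2^k$ copies of $\Pi$ contribute equally to the Euler number:
$$e=\frac{2^k}{2\pi}\int_\Pi\Omega.$$

The vector $g$ is isotropic and nonzero, so its projection $g^+$ to a positive plane never vanishes. This trivializes the tautological bundle. If $\omega$ is the resulting connection form, then $\Omega=\pm d\omega$. Along side $i$, the constant vector $v_i$ is a parallel unit section. Hence $\omega=-d\theta_i$ there, where $\theta_i$ is the angle from $g^+$ to $v_i$. Because $g^+\cdot v_i=g\cdot v_i=1$, this angle stays in $(-\pi/2,\pi/2)$.

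Let $\delta_i=\pm1$ be the orientation of the basis $(v_{i-1},v_i)$ of $V_i$. In this plane, $g^+=v_{i-1}+v_i$. So $\theta_i$ runs from $\delta_i\pi/4$ to $-\delta_{i+1}\pi/4$ along side $i$, and Stokes' theorem gives
$$\int_\Pi d\omega=\frac\pi2\sum_i\delta_i.$$

Each $T_w$ is connected to the identity through real isometries. By (\ref{pair}), $\delta_i$ is then the orientation of $(\ell,\ell-g+u_i)$. As a function of $u_i$, this sign is constant on each sheet of the hyperboloid. It differs on the two sheets, since the isometry which fixes $\ell,g$ and acts as $-1$ on $K$ reverses the orientation of positive planes. By Step 1 we have $\sum\delta_i=\pm m$, and so $e=\pm2^{k-2}m\neq 0$.
\end{proof}\noindent
These bundles are trivial near the boundary. If a closed manifold contains disjoint copies of the $P_m$, we may thus extend by the identity and obtain a smooth bundle over the product of the corresponding surfaces.

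\begin{cor}\label{two}
There is a smooth family with fiber $X_{2,3}$ whose theta series is a nonzero multiple of $\vartheta F$.
\end{cor}
\begin{proof}
Use the inclusion $P_2\subset X_{2,3}$. By Corollary \ref{odd}, $\Theta=e\,\vartheta F$.
\end{proof}\noindent
The second generator of the ring of modular forms comes from two copies of $P_1$ whose lattices are glued nontrivially.

\begin{prop}\label{four}
There is a smooth family with fiber $X_{4,6}$ whose theta series is a nonzero multiple of $\vartheta^{10}$.
\end{prop}
\begin{proof}
Let $\Lambda=H_2(P_1,\Z)$. It is the sum of $\Z\Sigma$ and an odd unimodular lattice. Its dual is $\Lambda\cup\Lambda'$, where $\Lambda'=\Lambda+\Sigma/2$. The monodromy over $B_1$ preserves both cosets. Let $e\neq 0$ be the Euler number of this bundle, and put
$$a_0=N(\{v\in\Lambda:v^2=-1\}),\qquad a_1=N(\{v\in\Lambda':v^2=-\tfrac12\}).$$

We first compute these two numbers. Let $Q$ be the negative definite root lattice $A_1$ or $E_7$, with trivial monodromy, and let $Q'$ be the nontrivial coset of $Q$ in its dual. Then
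$$(\Lambda\times Q)\cup(\Lambda'\times Q')$$
is an odd unimodular local system on $B_1$, of signature $(2,4)$ or $(2,10)$ respectively. By Corollary \ref{odd}, its theta series is
$$e\,\vartheta^2F=e(1-20x+\cdots)\qquad\text{or}\qquad e\,\vartheta^8F=e(1-8x+\cdots).$$
The nonzero vectors of $Q$ have square at most $-2$. For $A_1$, the coset $Q'$ has two vectors of square $-1/2$, and the others have square less than $-1$. For $E_7$, all vectors of $Q'$ have square at most $-3/2$. Comparing coefficients of $x$ by (\ref{product}), we find $a_0+2a_1=-20e$ and $a_0=-8e$. Hence $a_1=-6e$.

Next, $\CPb\#\CPb$ contains disjoint spheres of classes $e_1+e_2$ and $e_1-e_2$. To see them, take two lines in each summand, and delete small balls around the two intersection points. Glue the boundaries by $(z,w)\mapsto(z,\bar w)$, which matches the two Hopf links.

Attaching a copy of $X_{2,2}$ inside a tubular neighborhood of each sphere, we find two disjoint copies of $P_1$ in $X_{4,6}$. This gives a smooth family over $B_1\times B_1$. Since $e_1$ is half the sum of the two sphere classes, its lattice is
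$$(\Lambda\times\Lambda)\cup(\Lambda'\times\Lambda').$$
By (\ref{product}), this family has
$$N_0=e^2,\qquad N_1=2ea_0+a_1^2=20e^2.$$
Its theta series lies in $\vartheta^2\cdot\Mod_4$ by Corollary \ref{odd}. An element of this space is determined by its first two coefficients, and $\vartheta^{10}=1+20x+\cdots$. So $\Theta=e^2\vartheta^{10}$.
\end{proof}

\section{Proof of the Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
(a) A characteristic vector with $c^2>p-q$ has $c^2=p-q+8d$ for some $d\geq 1$. By Theorem \ref{vanish}, $N_m^{\sh}=0$ for all $m<q-p$. Now apply Lemma \ref{shadow} with $a=q-p$.

(b) The monomials $F^i\vartheta^{8j}$ with $2i+4j=p$ form a basis of $\Mod_p$. For each of them, write
$$X_{p,q}=iX_{2,3}\ \#\ jX_{4,6}\ \#\ (q-3p/2)\,\CPb,$$
taking the connected sums away from the copies of $P_1$ and $P_2$. We obtain a smooth family over $B_2^i\times B_1^{2j}$. By (\ref{product}), Corollary \ref{two}, and Proposition \ref{four}, its theta series is a nonzero multiple of
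$$(\vartheta F)^i\,\vartheta^{10j}\,\vartheta^{q-3p/2}=\vartheta^{q-p}\,F^i\vartheta^{8j}.$$
Disjoint unions and changes of orientation of the base give all integer combinations of these series.

(c) We use Freedman's theorem \cite{freed}: closed simply connected topological four-manifolds with a given odd unimodular form are classified by the Kirby-Siebenmann invariant, and both values occur. Let $M$ be the one with zero invariant and form
$$(-E_8)^{\oplus j}\oplus\langle-1\rangle^{\oplus(q-3p/2-8j)}.$$
Then $X_{p,3p/2}\#M$ has an odd indefinite form of signature $(p,q)$, so it is homeomorphic to $X_{p,q}$. It contains $p/2$ disjoint copies of $P_2$. The resulting topological family has theta series a nonzero multiple of
$$(\vartheta F)^{p/2}\,E_4^j\,\vartheta^{q-3p/2-8j}=\vartheta^{q-p}\cdot\frac{E_4^jF^{p/2}}{\vartheta^{8j}}.$$
The numerator is not divisible by $\vartheta^8$ in the polynomial ring $\Q[F,\vartheta^8]$. So the last factor has a pole of order exactly $j$ along $\vartheta^8=0$. This proves the independence.
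\end{proof}\noindent
For spin fibers, the constraint takes a stronger form.

\begin{cor}
Suppose that $X$ is spin and $q>p$. The theta series of a smooth family with fiber $X$ is a modular form for $SL_2(\Z)$ divisible by $\Delta^{(q-p)/8}$, where $\Delta$ is the discriminant cusp form. It vanishes if $q>2p$.
\end{cor}
\begin{proof}
The lattice is even, so $8$ divides $q-p$ and $\Theta(\tau+1)=\Theta(\tau)$. By Theorem \ref{kmthm}, $\Theta$ has level one and equals $\Theta^{\sh}$. By Theorem \ref{vanish}, it is $O(x^{(q-p)/4})$, whereas $\Delta=x^2+\cdots$. The quotient $\Theta/\Delta^{(q-p)/8}$ is therefore a modular form of weight $2p-q$.
\end{proof}\noindent
To pass from theta series to group homology, we need two results on the lattice $L$ of $X_{2,q}$. Let $\mathcal D$ be the space of positive planes in $L\otimes\R$.

\begin{thm}\label{blmm}\cite{blmm}
Let $q\geq 5$, and let $\Gamma'\subset\Gamma$ be a neat congruence subgroup. Then $H^2(\Gamma'\backslash\mathcal D,\Q)$ is spanned by the classes of the special divisors, which are the images of $v^\perp\subset\mathcal D$ for $v\in L$ with $v^2<0$.
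\end{thm}

\begin{thm}\label{wall}\cite{wall}
If a unimodular lattice has $p,q\geq 2$, then its orthogonal group is transitive on the primitive vectors of given square and given type (characteristic or not).
\end{thm}

\begin{proof}[Proof of Theorem \ref{mcg}]
The action on cohomology gives an isomorphism $\pi_0\Homeo_+(X)\simeq\Gamma$ by \cite{freed,quinn,gghkp}. The second homology of a group is the bordism group of oriented surfaces mapping to its classifying space. So by Corollary \ref{odd}, the theta series defines a linear map
$$\Theta:H_2(\Gamma,\Q)\to\vartheta^{q-2-8r}\cdot\Mod_{2+4r},\qquad r=\lfloor(q-3)/8\rfloor.$$
The target has dimension $r+1=\lfloor(q+5)/8\rfloor$. We claim that this map is an isomorphism.

For $0\leq j\leq r$, add the constant lattice $(-E_8)^{\oplus j}\oplus\langle-1\rangle^{\oplus(q-3-8j)}$ to the local system of Corollary \ref{two}. The sum has fiber isomorphic to $L$, and its theta series is a nonzero multiple of $E_4^j\,\vartheta^{q-2-8j}F$. These $r+1$ series are independent, so the map is surjective.

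For injectivity, we first note that Theorem \ref{wall} also holds for $\Gamma$. Write $L=H\oplus H\oplus\langle-1\rangle^{\oplus(q-2)}$, where $H$ is the hyperbolic plane. Every possible square and type has a primitive representative orthogonal to the first copy of $H$. The reflection in a vector of square 2 in that copy fixes this representative and lies outside $\Gamma$. Hence $O(L)$ and $\Gamma$ have the same orbits.

Now suppose that a local system on a surface has $\Theta=0$. Then $\Theta^{\sh}=0$ by Theorem \ref{kmthm}. Multiplying the vectors of $Z$ by a positive integer $t$ does not change $N(Z)$. Also, for $v$ primitive, $tv$ is characteristic exactly when $t$ is odd and $v$ is characteristic. By induction on $n>0$, it follows that $N$ vanishes on the primitive vectors of square $-n$, and on the primitive characteristic vectors of square $-n$. So it vanishes on every $\Gamma$-orbit of primitive negative vectors. By Theorem \ref{blmm} and the surjectivity of the transfer from $\Gamma'$ to $\Gamma$, the classes of these orbits span $H^2(\Gamma,\Q)$. Thus the surface is zero in $H_2(\Gamma,\Q)$, which proves the claim.

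Finally, every homomorphism from a surface group to $\pi_0\Diff_+(X)$ is the monodromy of a smooth family. By Theorem \ref{main}(a) and (b), the image of $H_2(\pi_0\Diff_+(X),\Q)$ corresponds under $\Theta$ to the line $\Q\cdot\vartheta^{q-2}F$.
\end{proof}

\begin{remark}
Theorem \ref{main} answers Question \ref{problem} over $\Q$ for $X_{p,q}$ with $2q\geq 3p$. For other fibers we have proved only the necessary condition (a). We have not treated the finer special cycle classes of finite index subgroups of $\Gamma$. These are the classes relevant when $p$ is odd, as for the K3 surface.
\end{remark}

\end{document}
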